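\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{defn}{Definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tO}{\widetilde O}

\title{The shape of the speed curve for biased random walk on planar
percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the speed of biased random walk on the supercritical percolation
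cluster of $\Z^2$ as a function of the bias. For every $p>1/2$, the ballistic
regime splits into finitely many intervals of strict monotonicity: the speed
increases on the first and decreases to zero on the last. For $p$ close to $1$
there are exactly two intervals. The speed is then unimodal, as predicted by
Barma and Dhar, and the best bias is asymptotic to $2(1-p)^{-3/2}$.
\end{abstract}

\section{Introduction}

Barma and Dhar \cite{BD} proposed the following description of a particle
that is pushed by a field through a disordered medium. Declare the edges of
$\Z^2$ open independently with probability $p\in(\frac12,1)$, and let $I$ be
the infinite open cluster. The {\bf level} $\ell(e)$ of an edge is the larger
of the first coordinates of its endpoints. Given a bias $\beta>1$, put
\[
w(e)=\beta^{\ell(e)}\ \text{ if $e$ is open},\qquad w(e)=0\ \text{ otherwise}.
\]
Conditionally on $0\in I$, the walk $Z_t=(X_t,Y_t)$ starts at the origin and
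chooses each step with probability proportional to $w$. Berger, Gantert and
Peres \cite{BGP} proved that $X_t\to\infty$. Their regeneration structure
shows that the speed $v(\beta)=\lim X_t/t$ exists almost surely and is
deterministic; see also \cite[Theorem 3.4]{Sz}. Their main theorem says that
$v$ is positive for small bias and zero for large bias. The subject of this
paper is the shape of the function $v$.

Let $\tau$ be the inverse correlation length of the dual percolation, and
define $\beta_c$ by
\[
\tau=\tau(p)=-\lim_{n\to\infty}\frac1n\log
P_{1-p}\big(0\leftrightarrow(n,0)\big),\qquad \beta_c=e^{2\tau}.
\]
Our main result holds in the whole supercritical phase.

\begin{thm}\label{main}
Let $p\in(\frac12,1)$. The speed is continuous on $(1,\infty)$ and vanishes
exactly on $[\beta_c,\infty)$. On $(1,\beta_c)$ it is smooth, and its
derivative has only finitely many zeros. There are $k\ge1$ and
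\[
1=\beta_0<\beta_1<\dots<\beta_{2k}=\beta_c
\]
such that, for $0\le i<k$, the speed is strictly increasing on
$(\beta_{2i},\beta_{2i+1})$ and strictly decreasing on
$(\beta_{2i+1},\beta_{2i+2})$.
\end{thm}

The picture predicted in \cite{BD} is that of a single maximum; see also
\cite[Section 1]{FH}, \cite{BF} and \cite{BGN}.

\begin{conjecture}\label{conj}
In Theorem \ref{main}, $k=1$ for every $p\in(\frac12,1)$.
\end{conjecture}

We prove this at high density, in a stronger form.

\begin{thm}\label{largep}
For every $p<1$ close enough to $1$, the function
$\lambda\mapsto1/v(e^\lambda)$ is strictly convex on $(0,\log\beta_c)$. In
particular $k=1$. The maximizer satisfies $\beta_1\sim2(1-p)^{-3/2}$ as
$p\to1$.
\end{thm}

For the remaining values of $p$ we do not prove Conjecture \ref{conj}:
Theorem \ref{main} still allows finitely many additional turning points.

Sznitman \cite{Sz} found the two speed regimes independently of \cite{BGP},
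for a variant of the model on $\Z^d$. The closest earlier work is that of
Fribergh and Hammond \cite{FH}. They proved that the speed is positive below
a critical bias and zero above it, and they identified this bias as $\beta_c$
in the plane. They left open both the critical case and the shape of the
curve, and they point out that their theorem does not exclude oscillations.
Fribergh \cite{Fr} expanded the speed to first order in $1-p$ at a fixed bias.
Regularity of the speed on a percolated ladder is studied in \cite{GMM}. Among
uniformly elliptic conductances, Berger, Gantert and Nagel \cite{BGN} showed
that the speed increases with the bias if the disorder is weak, and that it
need not do so in general.

The proofs are arranged as follows. Sections \ref{sec:traps} and
\ref{sec:net} contain estimates on percolation and on finite networks.
Sections \ref{sec:back} and \ref{sec:fresh} show that the walk stays in a box
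of polynomial size and quickly forgets its past. In Section \ref{sec:series}
we sort the steps by the depth $n$ of the trap in which they are made, and
obtain a series $1/v=\sum F_n$. Section \ref{sec:deep} shows that $F_n$ varies
like $\beta^n$ when $n$ is large, which controls $v$ near $\beta_c$. Section
\ref{sec:small} deals with $\beta$ near $1$. In Section \ref{sec:proof1} we
show that $1/v$ is quasi-analytic in between, and deduce Theorem \ref{main}.
Theorem \ref{largep} is proved in Section \ref{sec:proof2}. Derivatives are
never computed in infinite volume. Instead we show that finite approximations
converge very fast, bound their derivatives crudely, and interpolate.

\section{Bounds on the size of traps}\label{sec:traps}

Write $P$ for the percolation measure, and put
\[
\eps=1-p,\qquad\lambda=\log\beta,\qquad F(\lambda)=1/v(e^\lambda).
\]
Derivatives are taken in $\lambda$. We fix $p_*\in(\frac12,1)$ and allow any
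$p\in[p_*,1]$, with $\tau=\infty$ at $p=1$. Unless stated otherwise, the
positive constants $c,C$ depend only on $p_*$ and on the order of the
derivative being estimated, and not on $\beta$. They may change from line to
line.

The natural length scale is $L=\lceil1/\lambda\rceil$. In the estimates on the
walk we use only that $L$ is a positive integer with $\lambda L\ge\frac12$,
and with $\lambda L\le2$ unless $L=1$. So the same $L$ serves throughout
$[\lambda-\frac1{2L},\lambda]$. Distances are in the maximum norm, and
immaterial integer parts are omitted. Column $x$ is the set $\{z:z_1=x\}$. The
word ``connected'' refers to the lattice, and ``cluster'' to open edges.

As in \cite{BGP}, let $\widehat P$ be $P$ conditioned on the origin being
joined to infinity by open edges of level at most $0$. The half-plane
percolates when $p>\frac12$ \cite{Gr}, so $\widehat P\le CP$. Let $\PP$ be the
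joint law of a configuration with law $\widehat P$ and of the walk. Let $T_x$
be the hitting time of column $x$, and let $W_x=Z_{T_x}$. Let $\cF_x$ be
generated by the edges of level at most $x$ and by the walk up to $T_x$. Seen
from $W_x$, the edges of level greater than $x$ have law $P$ and are
independent of $\cF_x$.

\begin{defn}
The {\bf sill} $b(z)$ of a vertex $z$ is the largest $b$ such that some
infinite self-avoiding open path from $z$ uses only levels $\ge b$. It is
$-\infty$ if there is no such $b$. The {\bf depth} of a step from $z$ to $z'$
is $(\ell(zz')-b(z))_+$.
\end{defn}

Always $b(z)\le z_1+1$. The difference $z_1-b(z)$ is essentially the backtrack
function of \cite{FH}. Let $\HH_b$ be the graph on $\{z_1\ge b\}$ formed by
the open edges of level greater than $b$. Let $\cD_n$ be the event that
$(n,0)$ lies in a finite cluster of $\HH_0$ which meets column $0$. If a step
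in $I$ has depth $n\ge1$, then a translate of $\cD_n$ occurs at one of its
endpoints.

Call a dual path closed if it crosses only closed edges. We use the following
standard fact. A finite connected set $V\subset\{z_1\ge b\}$ is cut off from
infinity in this half-plane by a dual circuit, or by a dual arc with both ends
at abscissa $b+\frac12$, which crosses only boundary edges of $V$ of level
greater than $b$.

\begin{lemma}\label{deadend}
For $n\ge1$ we have $P(\cD_n)\le C\eps n^2e^{-2\tau n}$. If $p<1$, then also
$P(\cD_n)\ge c_p\,n^{-1}e^{-2\tau n}$ for some $c_p>0$.
\end{lemma}

\begin{proof}
By reflection, the FKG inequality and supermultiplicativity, two dual vertices
at distance $k$ are joined by a closed path with probability at most
$e^{-\tau k}$. Hence
\begin{equation}\label{arm}
P(\text{a closed path joins a given dual vertex to distance }k)
\le8ke^{-\tau k}.
\end{equation}
On $\cD_n$, the arc which cuts off the cluster crosses the horizontal axis at
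abscissa $k+\frac12$ for some $k\ge n$. The rest of the arc consists of two
disjoint closed paths, each reaching distance $k$. The BK inequality gives the
upper bound $\sum_{k\ge n}\eps(8ke^{-\tau k})^2$.

By \cite[Theorem A]{CIL}, the probability that $0$ and $(2n,0)$ lie in the
same finite cluster is asymptotic to a positive multiple of
$n^{-2}e^{-4\tau n}$. This event implies a translate of $\cD_n$ to the right
of column $n$, and its mirror image to the left. These two events are
independent, which gives the lower bound.
\end{proof}

In particular all vertices of $I$ have finite sill, almost surely. Counting
paths also gives $\eps\le e^{-\tau}\le3\eps$.

By \cite[Proposition 5.8]{Ke} and monotonicity in $p$, there is $c_0>0$ such
that the following has probability at most $Ce^{-ck}$: some self-avoiding dual
path or circuit with $k$ edges, starting at a given vertex, crosses fewer than
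$c_0k$ open edges. Let $\cG(r,R)$ be the event that for no $k\ge r$ is there
such a path or circuit inside $[-R-2k,R+2k]^2$. Then
\begin{equation}\label{good}
P(\cG(r,R)^c)\le CR^2e^{-cr}.
\end{equation}

\begin{lemma}\label{geom}
Suppose that $\cG(r,R)$ holds.
\\{\rm(a)} For every $b$, each connected component of
$U_b=\{z:b(z)\le b\le z_1\}$ that meets $[-R,R]^2$ has diameter less than $r$.
Moreover $b(z)>z_1-r$ for all $z\in I\cap[-R,R]^2$.
\\{\rm(b)} A connected set $V\subset[-R,R]^2$ with $|V|\ge r^2$ has at least
$c|V|^{1/2}$ open boundary edges.
\\{\rm(c)} Let $\rho\ge2r$, and let $Q\subset[-R,R]^2$ be a square of side at
most $6\rho$. Let $V,V'\subset Q$ be connected sets of diameter at least
$\rho$. If $f\ge a$ on $V$ and $f\le a'<a$ on $V'$, then the sum of
$(\nabla f)^2$ over the open edges of $Q$ is at least $c(a-a')^2$.
\end{lemma}

\begin{proof}
(a) Take a finite connected subset of the component which meets $[-R,R]^2$,
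and add the $\HH_b$-clusters of its points. The result is finite, and its
boundary edges of level greater than $b$ are closed. The closed arc or circuit
which cuts it off must have fewer than $r$ edges. This proves the first
assertion. If $z\in I$ and $b(z)\le b=z_1-r$, then the $\HH_b$-cluster of $z$
lies in $U_b$ and must reach column $b$, a contradiction.

(b) The outer boundary of $V$ is a dual circuit with at least $|V|^{1/2}$
edges.

(c) For $a'<t<a$, the edges of $Q$ leaving $\{f>t\}$ contain a minimal cutset
between $V$ and $V'$. This cutset is a dual circuit, or a dual path with both
ends on the boundary of $Q$. It has at least $\rho/2$ edges, since otherwise
one of its two sides would have diameter less than $\rho$. So at least
$c_0\rho/2$ of its edges are open. Integrating over $t$ gives
$\sum|\nabla f|\ge c\rho(a-a')$, and we conclude by Cauchy--Schwarz.
\end{proof}

\section{Electrical networks with a variable bias}\label{sec:net}

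See \cite{LP} for background. Let $\pi(z)$ be the total weight at $z$, let
$\cE(f,g)=\sum_ew\,\nabla f\,\nabla g$, and let $\cE(f)=\cE(f,f)$. For a
finite set $D$ and $z\in I\cap D$, let $\pi(z)G_D(u,z)$ be the expected number
of visits to $z$ before leaving $D$, starting from $u$. Then $G_D$ is
symmetric. The value $G_D(z,z)=\cE(G_D(\cdot,z))$ is the resistance between
$z$ and $D^c$. Let $N$ be the number of lattice edges touching $D$. Comparison
with a single path gives
\begin{equation}\label{green}
G_D(u,z)\le G_D(z,z)\le N\beta^{-b(z)}.
\end{equation}

\begin{lemma}\label{complex}
Let $D$ be a rectangle, let $u,z\in I\cap D$, and let $a$ be the level of a
lattice edge touching $D$. Put $g=\beta^aG_D(u,z)$.
\\{\rm(a)} In the complex disc of radius $cN^{-2}$ around any $\lambda>0$, the
function $g$ is analytic and $|g|\le2g(\lambda)$. Hence
$|g^{(j)}|\le CN^{2j}g$.
\\{\rm(b)} If $a\le b(z)$, then $|g^{(j)}|\le CN^{C}/\beta$ for $j\ge1$.
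\\{\rm(c)} Let $J\subset(0,\infty)$ be compact. For $\lambda\in J$ and
$|\theta|\le c_J/\log N$, the function $G_D(u,z)$ is analytic at
$\lambda+i\theta$. Its modulus there is at most the value of
$2\sqrt{G_D(u,u)G_D(z,z)}$ at $\lambda$.
\end{lemma}

\begin{proof}
Wire $D^c$ to one vertex and keep only its cluster. By the matrix-tree
theorem, $G_D(u,z)=\Sigma_{u,z}/\Sigma$. Here $\Sigma$ is the total weight of
all spanning trees, and $\Sigma_{u,z}$ is the total weight of certain spanning
forests with two components.

(a) Subtract $a$ from all levels. Then $g$ is a ratio of two sums of terms
$e^{k\lambda}$ with $|k|\le N^2$. In the disc, each term changes by a factor
within $\frac14$ of $1$.

(b) If the total level of a spanning tree is not maximal, it can be increased
by exchanging one edge. This operation is at most $N^2$-to-one. So for complex
$\beta$ with $|\beta|\ge4N^2$, the maximal trees carry at least three quarters
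of $\Sigma(|\beta|)$. They all have the same phase, whence
$|\Sigma(\beta)|\ge\Sigma(|\beta|)/2$. By (\ref{green}), $g$ is thus an
analytic function of $\zeta=1/\beta$, bounded by $2N$ for
$|\zeta|\le1/(4N^2)$. Since $d/d\lambda=-\zeta\,d/d\zeta$, Cauchy's estimate
gives the claim for $\beta\ge8N^2$. For smaller $\beta$, use (a) and $g\le N$.

(c) Let $\Delta$ be the Dirichlet Laplacian at the real parameter $\lambda$.
Write the map $f\mapsto\sqrt w\,\nabla f$ as $V\Delta^{1/2}$ with $V$ an
isometry, and let $\Pi=VV^*$. The entry $\Pi(e,e')$ equals
$\sqrt{w(e)/w(e')}$ times the current through $e'$ when a unit current is sent
between the ends of $e$. This current is at most $1$ in absolute value, and
$\Pi$ is symmetric. Therefore
\[
|\Pi(e,e')|\le\beta^{-|\ell(e)-\ell(e')|/2}.
\]
Let $U$ be multiplication by $e^{i\theta\ell(e)}$. Delete from $U^*\Pi U$ the
entries with $|\ell(e)-\ell(e')|>K=\lceil C_J\log N\rceil$. This changes the
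matrix by at most $\frac18$ in norm. What remains is a trigonometric
polynomial in $\theta$ of degree $K$ and norm at most $\frac98$. By
Bernstein's inequality, $\|U^*\Pi U-\Pi\|\le\frac12$ for $|\theta|\le1/(5K)$.
Hence $\|V^*UVf\|=\|U^*\Pi UVf\|\ge\|f\|/2$ for all $f$. The Laplacian at
$\lambda+i\theta$ is
\begin{equation}\label{factor}
\Delta^{1/2}(V^*UV)\Delta^{1/2},
\end{equation}
and inverting it gives the result.
\end{proof}

The next lemma is a form of Caccioppoli's inequality.

\begin{lemma}\label{cutoff}
Let $A,B$ be disjoint sets and let $z\in I\setminus(A\cup B)$. Suppose that
the set $D$ of vertices which the walk from $z$ can visit before hitting
$A\cup B$ is finite. Let $h(u)$ be the probability, from $u$, of hitting $A$
before $B$. If $\eta$ vanishes on $A$, then
$\cE(\eta h\one_D)\le\sum w(\nabla\eta)^2$, where the sum is over the edges
that touch $D$ but not $B$.
\end{lemma}

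\begin{proof}
On an edge $uu'$ we have
$(\nabla(\eta h))^2=\nabla h\,\nabla(\eta^2h)+h(u)h(u')(\nabla\eta)^2$.
Multiply by $w$ and sum over the edges touching $D$. The first term sums to
zero, because $h$ is harmonic in $D$ and $\eta^2h$ vanishes on $A\cup B$.
\end{proof}

Finally, we recall the Landau--Kolmogorov inequality for supremum norms on an
interval $J$:
\begin{equation}\label{LK}
\|f^{(j)}\|\le C\Big(|J|^{-j}\|f\|+
\|f\|^{\frac1{j+1}}\,\|f^{(j+1)}\|^{\frac j{j+1}}\Big).
\end{equation}

\section{Bounds for back-stepping and sideways motion}\label{sec:back}

Exit estimates for a fixed bias appear in \cite{BGP} and \cite{FH}. We need
one that is uniform as $\beta\to1$ and as $\beta\to\infty$.

\begin{prop}\label{path}
There is a constant $L_0$ such that, for every $k\ge1$, the following hold
with $\PP$-probability at least $1-Ce^{-k^c}$.
\\{\rm(a)} $X_t\ge X_{t'}-L\sqrt k$ and $|Y_t|\le(kL)^2$ whenever
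$t'\le t\le T_{kL}$.
\\{\rm(b)} If $L\ge L_0$ and $k\le L^{40}$, then $T_{kL}\le CkL^2$.
\end{prop}

\begin{proof}
We may assume that $k$ is large. We cut the path into stages and give stage
$i$ a height $\xi_i$. Suppose that for some $\rho\ge1$ the increment
$\xi_{i+1}-\xi_i$ is always at least $-2\rho$, and is at least $1$ with
conditional probability at least $1-1/(20\rho)$. Then the conditional mean of
$e^{-(\xi_{i+1}-\xi_i)/(2\rho)}$ is at most $1-1/(4\rho)$. By Markov's
inequality, for each $i<j$,
\begin{equation}\label{stages}
\xi_j-\xi_i\ge\frac{j-i}4-\frac{\sqrt k}2
\quad\text{except with probability }e^{-\sqrt k/(4\rho)}.
\end{equation}
Put $R=2(kL)^2$. In each of the two cases below we fix a configuration in
$\cG(r,R)$. By (\ref{good}), this costs at most $Ce^{-k^c}$.

\medskip\noindent{\em Case 1: $k\ge L^{40}$.}
Let $\rho=r=\lceil k^{1/20}\rceil\ge L^2$ and $H=r^{10}$. A stage starting at
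$z$ has height $b=b(z)$, and ends on hitting
\[
B=\{u:b(u)>b\}\quad\text{or}\quad
A=\{u\notin B:\ u_1\le b-r\text{ or }|u_2-z_2|\ge H+r\}.
\]
By Lemma \ref{geom}(a), $|X_t-b|\le r$ during the stage, and the height drops
by at most $2r$. The first $8kL$ stages therefore stay in $[-R/2,R/2]^2$.

Start from the function $(1-|u_2-z_2|/H)_+\one\{u_1>b-r\}$. On each component
of $U_b$, replace it by its value at one point of the component, choosing $z$
if $z$ belongs to it. The result $\eta$ is $1$ at $z$ and $0$ on $A$. An edge
of level greater than $b$ which avoids $B$ lies within one component of $U_b$,
so $\nabla\eta=0$ there. With $f=\eta h\one_D$, Lemma \ref{cutoff} gives
\[
\cE(f)\le C\beta^b\big(Lr^2/H+H\beta^{1-r}\big).
\]
Now follow an infinite self-avoiding open path from $z$ with levels $\ge b$.
After its first step it stays in one component of $U_b$ until it meets $B$,
which takes at most $r^2+1$ steps. Thus $\cE(f)\ge\beta^bh(z)^2/(r^2+1)$. It
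follows that $h(z)^2\le Cr^{-5}$, so $h(z)\le1/(20r)$. Applying (\ref{stages})
to all $i<j\le8kL$ gives (a).

\medskip\noindent{\em Case 2: $L\ge L_0$ and $k\le L^{40}$.}
Let $r=\lceil\sqrt L\rceil$, and let $\rho$ be a large integer constant. A
stage starting at $z$ has height $z_1/L$, and ends on hitting
\[
B=\{u_1\ge z_1+L\}\quad\text{or}\quad
A=\{u\notin B:\ u_1\le z_1-2\rho L\text{ or }|u_2-z_2|\ge\rho^4L\}.
\]
The first $8k$ stages stay in $[-R/2,R/2]^2$. Let $\eta$ be the product of two
piecewise linear functions. The first rises from $0$ to $1$ as $u_1-z_1$ goes
from $-2\rho L$ to $-\rho L$. The second falls from $1$ to $0$ as $|u_2-z_2|$
goes from $L$ to $\rho^4L$. Lemma \ref{cutoff} gives
$\cE(f)\le C\rho^{-4}\beta^{z_1}$, with $C$ independent of $\rho$.

If $h(z)>0$, the maximum principle gives a path from $z$ to $A$ on which
$h\ge h(z)$. Apply Lemma \ref{geom}(c) in the square $z+[-L,L]^2$, to the
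initial part of this path and to the right side of the square. We get
$\cE(f)\ge c\beta^{z_1}h(z)^2$. So $h(z)\le C\rho^{-2}\le1/(20\rho)$, and
(\ref{stages}) for $i<j\le8k$ gives (a). It also shows that $T_{kL}$ is
reached within $8k$ stages.

For (b) it suffices to show that the expected exit time from $D$ is at most
$CL^2$, from every starting point $u\in D$. Indeed, the Markov property then
gives each stage an exponential tail on the scale $L^2$. Rescale the weights
of the open edges touching $D$ to be of order $1$. Let $g=G_D(u,\cdot)$, and
let $m(t)$ be the size of the connected set $\{g>t\}$. We have
$\cE(g\wedge2t)\le\cE(g,g\wedge2t)\le2t$. By Cauchy--Schwarz,
\[
\int_t^{2t}\#\{\text{open boundary edges of }\{g>t'\}\}\,dt'
\le C\sqrt{t\,m(t)}.
\]
Lemma \ref{geom}(b) now gives $m(2t)\le Cm(t)/t$ whenever $m(2t)\ge r^2$. Two
applications yield $m(4t)\le\max(r^2,CL^2/t^2)$. Every nonempty finite subset
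of $I$ has an open boundary edge, so $m(2t)>0$ implies $t\le Cm(t)$. Hence
$m(t)=0$ for $t\ge CL$. Altogether $\sum g=\int_0^\infty m(t)\,dt\le CL^2$.
\end{proof}

Let $\cA_k$ be the event that the conclusions of Proposition \ref{path} hold
for all of $k,2k,4k,\dots$ Then $\PP(\cA_k^c)\le Ce^{-k^c}$, and on $\cA_k$
\begin{equation}\label{noreturn}
X_t\ge x-L\sqrt{\max(k,2x/L)}\qquad\text{for all }x\ge0\text{ and }t\ge T_x.
\end{equation}
From now on, $\delta(M)$ denotes any quantity bounded by $CM^Ce^{-(M/L)^c}$,
where $M\ge L$.

\begin{lemma}\label{expback}
Let $\lambda$ range over a compact set $J\subset(0,\infty)$, and let the
constants depend on $J$. For $x\ge2$, the following holds with probability at
least $1-Ce^{-cx}$. We have $|Y_t|<x^C$ for $t\le T_{3x}$, and $X_t>y-x$ for
all $0\le y\le3x$ and $t\ge T_y$.
\end{lemma}

\begin{proof}
Take $k=x^C$ with $\PP(\cA_k^c)\le Ce^{-x}$. On $\cA_k$, the walk leaves
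$D=(-kL,kL)\times[-(kL)^2,(kL)^2]$ on the right and never returns to column
$3x$. On $\cG(x/2,(kL)^2)$, start the walk at any $z\in I\cap D$. By
(\ref{green}) and Lemma \ref{geom}(a), the expected number of visits to column
$z_1-x$ before leaving $D$ is at most $Cx^C\beta^{-x/2}$. Apply this at each
$W_y$.
\end{proof}

\section{The environment at a fresh epoch}\label{sec:fresh}

Let $\omega_x$ be the configuration seen from $W_x$. Let $\Xi_x$ be the pair
formed by $\omega_x$ and the path $(Z_{T_x+t}-W_x)_{t\ge0}$.

\begin{prop}\label{forget}
Let $x'\ge x\ge1$, and retain in $\Xi_x$ and $\Xi_{x'}$ only the edges of
level greater than $-x/2$. The total variation distance between the two laws
is at most $Ce^{-(x/L)^c}$. For $\lambda$ in a compact set
$J\subset(0,\infty)$, it is at most $C_Je^{-c_Jx}$.
\end{prop}

The proof uses regenerations. For small bias they must occur on the scale $L$,
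and we obtain them from a Harnack-type bound. This idea is familiar from work
on the Einstein relation \cite{GMP}.

Let $e_1=(1,0)$. Sample the edges of positive level, and run the walk from
$e_1$. Restrict the resulting law to the event that $\{0,e_1\}$ is open and
that the walk never hits column $0$. Multiply it by $\beta$, and call this
measure $\nu$.

\begin{claim}\label{mass}
The total mass of $\nu$ is at least $c(\beta-1)$.
\end{claim}

\begin{proof}
For a dual vertex, let $\psi$ be the largest ordinate that can be reached from
it along a closed path. For an oriented edge $e$, let $\phi(e)$ be the value
of $\psi$ on its left minus the value on its right. Then $\phi$ is a
stationary divergence-free flow which vanishes on closed edges. Its mean is
$1$ on edges pointing right, and its fourth moment is bounded, by (\ref{arm}).

Let $h$ be the probability of hitting column $d$ before column $0$. Sums below
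run over one vertical period of the strip between these columns. Let $\alpha$
be an integrable flow, covariant under vertical shifts and divergence-free
inside the strip. Summation by parts gives
$E\sum\alpha\nabla h=E\alpha(0,e_1)$. Use this for $\alpha=\phi$ and for
$\alpha=w\nabla h$. By Cauchy--Schwarz,
\[
1\le E\sum w(\nabla h)^2\cdot E\sum\phi^2\beta^{-\ell}
\le E[w(0,e_1)h(e_1)]\cdot\frac C{\beta-1}.
\]
Now let $d\to\infty$.
\end{proof}

\begin{claim}\label{harnack}
There is a constant $\gamma>0$ with the following property. Let $L\ge L_0$,
let $\cG(\lceil\sqrt L\rceil,R)$ hold, and let
$D=z+[-4L,4L]^2\subset[-R,R]^2$. If $z,u\in I$ and $|u-z|\le L$, then
$\beta^{z_1}G_D(z,u)\ge\gamma$.
\end{claim}

\begin{proof}
We may take $z=0$. Let $g=G_D(\cdot,0)$ and $Q=[-3L,3L]^2$. Choose $\eta$
equal to $1$ on $Q$ and to $0$ off $D$, with $\cE(\eta)\le C$. Decomposing at
the last visit to $Q$ before leaving $D$ shows that $1$ is at most the
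conductance between $Q$ and $D^c$, times the maximum of $g$ on the boundary of
$Q$. So this maximum is at least $c$. By the maximum principle, $g\ge c$ on a
path from $0$ to the boundary of $Q$. By the minimum principle, $g\le g(u)$ on
a path from $u$ to the boundary of $Q$.

We finish with Moser's logarithmic estimate. Let $f=g+t$ with $t>0$. On an
edge $yy'$,
\[
\nabla f\,\nabla(\eta^2/f)=(\nabla\eta)^2-f(y)f(y')\,(\nabla(\eta/f))^2.
\]
We have $\cE(f,\eta^2/f)\ge0$, and
$(\nabla\log f)^2\le(\nabla f)^2/(f(y)f(y'))$. Hence the sum of
$(\nabla\log f)^2$ over the open edges of $Q$ is at most $C$. Lemma
\ref{geom}(c), applied to the two paths, gives $c+t\le C(g(u)+t)$. Let
$t\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{forget}]
Summing over dyadic scales, we may assume that $x'\le2x$. We may also assume
that $k=x/L$ is large. If $L\ge L_0$ and $k\le L^{40}$, put $K=L$ and take
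$\gamma$ from Claim \ref{harnack}. Otherwise put $K=0$ and
$\gamma=1/(\beta+3)$.

Let $W'_y$ be the position at the last visit to column $y$, and let
$Q_y=W_y+[-4K,4K]^2$. Suppose that $|W'_y-W_y|\le K$, and that the walk stays
in $Q_y$ between its first and last visits to the column. Then we {\bf mark}
$y$ with probability $\min\{1,\gamma\beta^{-y}/G_{Q_y}(W_y,W'_y)\}$, using an
independent uniform variable. We add the variables of the columns before $y$
to $\cF_y$.

Fix the configuration, $W_y$, and a point $u$ of column $y$ with
$|u-W_y|\le K$. The probability that $y$ is marked, that $W'_y=u$, and that
the rest of the path lies in a set $E$, is
\[
\min\{\beta^yG_{Q_y}(W_y,u),\gamma\}\cdot\beta^{-y}w(u,u+e_1)\,
P^\omega_{u+e_1}(E,\ \text{column $y$ is never hit}),
\]
where $P^\omega$ is the law of the walk in the given configuration. If the
minimum is replaced by $\gamma$, only edges of level greater than $y$ are
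involved. Consider the pair formed by these edges and the rest of the path,
seen from $W'_y$. Given $\cF_y$, its law on the event that $y$ is marked is
therefore $(2K+1)\gamma\nu$, minus a defect.

For $K=0$ there is no defect. For $K=L$, a defect arises only if
$\cG(\lceil\sqrt L\rceil,L^{100})$ or $\cA_{L^{41}}$ fails, so its expected
mass is at most $Ce^{-L^c}$. By Claim \ref{mass}, the mass $\chi$ of
$(2K+1)\gamma\nu$ is at least $c$ if $K=L$, and at least $c/L$ if $K=0$.

Call the columns $y=\lfloor x/2\rfloor-(5K+1)i\ge0$, $i\ge0$, candidates. If a
candidate $y$ is marked, then the restricted $\Xi_x$ and the marks of all
later candidates are functions of the pair above and of further uniform
variables. Decompose according to the last marked candidate. Up to the defects
and the probability that no candidate is marked, the restricted law of $\Xi_x$
is then a measure determined by $\nu$ and the distances $x-y$. Shifting the
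candidates by $x'-x$ gives the same measure for $\Xi_{x'}$.

It remains to find a marked candidate. Let $d=\lceil3L\sqrt k\rceil$, and
choose $c\sqrt k$ candidates at mutual distances at least $d$. Give $y$ a
provisional mark by applying the rule above to the path stopped at $T_{y+d}$.
This is an $\cF_{y+d}$-measurable event, and it occurs whenever $y$ is marked.
So, up to the defects, the probability of seeing no provisional mark is at
most $e^{-c\chi\sqrt k}$. On $\cA_k$ every provisional mark is a mark, by
(\ref{noreturn}). This proves the first bound.

For the second bound take $K=0$, and use successive attempts as in \cite{SZ}.
Try the first candidate. If it is not marked, we learn this at a stopping
time, and we then try the first column not yet visited. Given the past, each
attempt succeeds with probability $\chi$. The probability that it fails after
advancing $d$ columns is at most
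$4\PP(\text{column $0$ is visited after }T_d)$, which is at most $Ce^{-cd}$ by
Lemma \ref{expback}. Hence the number of columns used before the first success
has an exponential tail.
\end{proof}

\section{A series for the inverse speed}\label{sec:series}

For $x,n\ge0$, let $N_{x,n}$ be the number of steps of depth $n$ that the walk
makes from vertices of sill $x+1$. These steps start in columns between $x$
and $x+n+1$. So $N_{x,n}$ is a fixed function of $\Xi_x$, involving only edges
of positive level. Let $N^M_{x,n}$ count those steps which are made before
leaving
\[
\Lambda_M=(-2M,2M)\times(-9M^2,9M^2).
\]
For $M\ge n+L$, put
\begin{equation}\label{FnM}
F_{n,M}=\EE N^{2M}_{M,n}=\widehat E\sum w(zz')\,G_{\Lambda_{2M}}(0,z).
\end{equation}
The sum is over the steps $(z,z')$ of depth $n$ with $z\in\Lambda_{2M}$ and
$b(z)=M+1$. Put $a_0=1$, and $a_n=\eps e^{-2\tau n}$ for $n\ge1$.

\begin{prop}\label{series}
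The limits $F_n=\lim_{x\to\infty}\EE N_{x,n}$ exist and are smooth functions
of $\lambda>0$. For $j\ge0$ and $M\ge n+L$,
\begin{equation}\label{approx}
|F_n^{(j)}-F_{n,M}^{(j)}|\le\beta^n\delta(M),\qquad
|F_{n,M}^{(j)}|\le CM^Ca_n\beta^n.
\end{equation}
For every finite $\tau'\in(0,\tau]$,
\begin{equation}\label{Fnbound}
|F_n^{(j)}|\le C\big(L(n+1)(1+\tau')\big)^C(\beta e^{-2\tau'})^n.
\end{equation}
Moreover $F\ge\sum_nF_n$, with equality for $\beta<\beta_c$. In particular $F$
is finite and smooth on $(0,2\tau)$.
\end{prop}

\begin{proof}
Let $M\ge x+n+L$. By (\ref{green}), the expected number of counted steps
before leaving $\Lambda_M$ is at most $CM^C\beta^n$, in every configuration
and from every starting point. The Markov property and Lemma \ref{deadend}
give
\[
\EE(N^M_{x,n})^q\le CM^Ca_n\beta^{qn}\qquad(q\le8).
\]
If $M/L$ is large, then $N^M_{x,n}=N_{x,n}$ on $\cA_{2M/L}$. Apply
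Cauchy--Schwarz to $N^{2M}_{x,n}-N^M_{x,n}$, and sum over dyadic multiples of
$M$. For $q\le4$ this gives
\begin{equation}\label{moments}
\|N_{x,n}-N^M_{x,n}\|_q\le\beta^n\delta(M),\qquad
\|N_{x,n}\|_q\le\beta^n\big(CM^Ca_n^{1/q}+\delta(M)\big).
\end{equation}
By Proposition \ref{forget}, Cauchy--Schwarz and another dyadic sum,
\begin{equation}\label{cauchy}
|\EE N_{x,n}^q-\EE N_{x',n}^q|\le\beta^{qn}\delta(x)
\qquad(x'\ge x\ge n+L,\ q=1,2).
\end{equation}
So $F_n$ exists, and (\ref{approx}) holds for $j=0$. Lemma \ref{complex}(a)
gives the second bound in (\ref{approx}) for all $j$. Next apply (\ref{LK}) to
$F_{n,2M}-F_{n,M}$ on $[\lambda-\frac1{2L},\lambda]$, and sum dyadically. This
gives smoothness and the first bound. Taking for $M$ a large power of
$2L(n+1)(1+\tau')$ gives (\ref{Fnbound}). By (\ref{moments}) and
(\ref{cauchy}), the right side of (\ref{Fnbound}) also bounds
$\sup_x\EE N_{x,n}$.

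Let $S_x=\sum_{0\le y<x}\sum_nN_{y,n}$. This is the number of times $t$ with
$1\le b(Z_t)\le x$. Note that
\begin{equation}\label{sandwich}
b(Z_t)\le x\ \text{ if }t<T_x,\qquad
b(Z_t)>x\ \text{ if }X_{t'}>x\text{ for all }t'\ge t.
\end{equation}
Hence the law of large numbers gives $S_x/x\to F$ almost surely. For fixed
$n_0$, the part of $S_x/x$ with $n\le n_0$ is bounded in mean square, by
(\ref{cauchy}). Taking expectations gives $\sum_{n\le n_0}F_n\le F$. If
$\beta<\beta_c$, then $\EE S_x/x\to\sum F_n$ by dominated convergence, and
Fatou's lemma gives $F\le\sum F_n$.
\end{proof}

The next lemma refines the dead end argument of \cite{BGP}.

\begin{lemma}\label{lower}
Let $p<1$. Then $\sum_nF_n\ge c\sum_{n\ge1}(\beta/\beta_c)^n/n$, where $c>0$
depends on $p$ and is locally uniform in $\beta>1$.
\end{lemma}

\begin{proof}
Move the origin to $W_x$, and let $n\ge1$. Every visit to a vertex $z$ with
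$z_1=n+1$ and $b(z)=1$ is counted in $N_{x,n}+N_{x,n+1}$. Consider the visits
to $z$ before the first return to column $0$. By reversing paths, their
expected number is $\pi(z)/\pi(0)$ times the probability that the walk from
$z$ first hits column $0$ at the origin. Here $\pi(z)/\pi(0)\ge\beta^n/4$. Sum
over $z_2$ and use translation invariance. With $z=(n+1,0)$, we get
\[
F_n+F_{n+1}\ge\tfrac14\beta^n\,
E\big[\one\{b(z)=1\}\,P^\omega_z(\text{column $0$ is hit})\big].
\]
If $b(z)=1$, the walk from $z$ hits column $1$. The horizontal edges of level
$1$ affect neither the hitting point nor the event $\{b(z)=1\}$. So the next
step goes left with conditional probability at least $p/(\beta+3)$. Thus
$F_n+F_{n+1}\ge c\beta^nq_n$, where $q_n=P(b(0)=-n)$.

On $\cD_n$, the finite cluster is joined to infinity through the left
half-plane with conditional probability at least $c$. So
$\sum_{m\ge n}q_m\ge cP(\cD_n)$. Consequently
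$\sum\beta^nq_n\ge c\sum\beta^nP(\cD_n)$, and Lemma \ref{deadend} applies.
\end{proof}

\section{Deep traps}\label{sec:deep}

A deep planar trap has a wide mouth rather than a single entrance \cite{FH}.
We avoid describing it. The walk decides whether to fall in within a few
columns of the mouth, unless a second trap lies alongside, and a second trap
costs a third dual path.

\begin{prop}\label{deep}
There is a constant $C_1$ such that, if $p<1$, $\beta\le\beta_c$ and
$n\ge(L(2+\tau))^{C_1}$, then
\[
F_n^{(j)}\ge\tfrac12n^jF_n-Ce^{-n^c}\qquad(j=1,2).
\]
\end{prop}

\begin{proof}
We use three scales,
\[
M=n^{C_2},\qquad m=\lfloor n^{1/(12C_3)}\rfloor,\qquad y=m^{C_3}.
\]
Choose the integers $C_2,C_3$ so that $\delta(M)\le Ce^{-n^3}$ and
$\delta(y)\le Ce^{-m^3}$ whenever $L\le m$. Then choose $C_1$ so that $m$ is
large and $m\ge\max(L^2,\tau)$. All estimates below hold throughout
$J=[\lambda-\frac1{2L},\lambda]$.

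Let $\Lambda=\Lambda_M$, and let $N\le CM^3$ be the number of edges touching
it. Let $\Gamma$ be the set of steps $(z,z')$ of depth $n$ with $z\in\Lambda$
and $b(z)=-4m$. Put
\[
f(\omega)=\sum_\Gamma\beta^{n-4m}G_\Lambda(0,z).
\]
Then $\EE f(\omega_M)$ is the mean number of steps counted by $N_{M-4m-1,n}$
between $T_M$ and the next exit from $W_M+\Lambda$. On $\cA_{2M/L}$ there are
no other counted steps. So (\ref{moments}) and (\ref{cauchy}) give
\begin{equation}\label{first}
|F_n-\EE f(\omega_M)|\le\beta^n\delta(M)\le Ce^{-n}.
\end{equation}

Delete the edges of level at most $-5m$, and lower all levels above $-3m$ to
$-3m$. Let $\widetilde R(z)$ be the resistance between $z$ and $\Lambda^c$ in
the resulting network. Put
\[
\widetilde f(\omega)=\sum_\Gamma\beta^{n-4m}\widetilde R(z)\,
\one\{0\text{ and $z$ lie in the same cluster of }\HH_{-3m}\}.
\]

\begin{claim}\label{window}
$\EE|f(\omega_M)-\widetilde f(\omega_M)|\le Ce^{-n^c}$.
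\end{claim}

\begin{proof}
Before and after each of the two changes, the resistance is at most
$N\beta^{4m}$, as in (\ref{green}). The deletion changes the conductance by at
most $N\beta^{-5m}$, by Dirichlet's principle. The lowering changes the
resistance by at most $N\beta^{3m}$, by Thomson's principle. Hence
$|\widetilde R(z)-G_\Lambda(z,z)|\le2N^3\beta^{3m}$.

The energy of $G_\Lambda(\cdot,z)$ is at most $N\beta^{4m}$. So this function
varies by at most $N^2\beta^{7m/2}$ on each cluster of $\HH_{-3m}$. Up to this
error, $G_\Lambda(0,z)$ equals $G_\Lambda(z,z)$ if the cluster of $0$ contains
$z$, and equals $0$ if that cluster leaves $\Lambda$. Let $\cT$ be the event
that $0\in I$ and that neither case holds for some $(z,z')\in\Gamma$. When
$0\in I$ we obtain
\[
|f-\widetilde f|\le CM^C\beta^n
\big(\beta^{-m/2}\one\{\Gamma\ne\emptyset\}+\one_\cT\big).
\]
By Lemma \ref{deadend}, $P(\Gamma\ne\emptyset)\le CM^Ce^{-2\tau n}$.

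On $\cT$, two distinct finite clusters of $\HH_{-3m}$ cross the strip of
levels $(-3m,0]$. So the strip has three disjoint closed dual crossings, lying
above, between and below the two open ones. Each has horizontal extent $3m$.
On $\cG(M,9M^2)$ they lie within distance $M+1$ of $\Lambda$. Independently, a
translate of $\cD_{n-4m}$ occurs among the edges of positive level. By
(\ref{arm}), (\ref{good}) and the BK inequality,
\[
P(\cT)\le CM^C\big(e^{-9\tau m}e^{-2\tau(n-4m)}+e^{-cM}\big)
\le CM^Ce^{-2\tau n-\tau m}.
\]
Finally, by Proposition \ref{path} and a union bound over the value of $W_M$,
every event $E$ satisfies $\PP(\omega_M\in E)\le CM^2P(E)+\delta(M)$. The
claim follows, since $\beta\le e^{2\tau}$ and
$\beta^{-m/2}\le e^{-\sqrt m/4}$.
\end{proof}

Let $g$ be the average of $\widetilde f$ over the edges of positive level.
Then $\EE\widetilde f(\omega_x)=\EE g(\omega_x)$ for all $x$. The function $g$
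depends only on the levels in $(-5m,0]$, and
\[
0\le g\le CM^C\beta^nP(\cD_{n-4m})\le CM^Ce^{8m^2}.
\]
Define
\[
\widetilde F_n=\EE\big[\widetilde f(\omega_y);\
\text{the walk stays in $\Lambda_y$ until }T_y\big].
\]
By Propositions \ref{forget} and \ref{path},
$|\EE g(\omega_M)-\widetilde F_n|\le\delta(y)\sup g$. With (\ref{first}) and
Claim \ref{window}, this gives $|F_n-\widetilde F_n|\le Ce^{-n^c}$ on $J$.

Now $\beta^{-n}\widetilde F_n$ is an average of sums of products of two
nonnegative factors. The first is the probability of leaving the rectangle
$D=\Lambda_y\cap\{z_1<y\}$ at a given point $u$ of column $y$. It equals
$w(u-e_1,u)G_D(0,u-e_1)$, so Lemma \ref{complex}(a) applies to it with radius
$cy^{-6}$. The second is $\beta^{-4m}\widetilde R(z)$, a resistance in a
network with levels in $[-m,m]$. A complex change of $\lambda$ by at most
$1/(3m)$ multiplies its weights by a diagonal matrix $U$ with
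$\|U-1\|\le\frac12$. By the formula (\ref{factor}), the resistance stays
analytic and its modulus at most doubles.

Since $y^6\le\sqrt n$, Cauchy's estimate bounds the $j$-th derivative of
$\beta^{-n}\widetilde F_n$ by $Cn^{j/2}$ times its value. Therefore
\[
\widetilde F_n^{(j)}=n^j\widetilde F_n\big(1+O(n^{-1/2})\big)\qquad(j\le3).
\]
By this and (\ref{Fnbound}), the first three derivatives of
$F_n-\widetilde F_n$ are at most $Cn^C$ on $J$. By (\ref{LK}), the first two
are at most $Ce^{-n^c}$. The proposition follows.
\end{proof}

\section{Small bias}\label{sec:small}

In this section $L$ is a large integer, and $\lambda=s/L$ with
$s\in[\frac12,2]$.

\begin{prop}\label{small}
Let $L\to\infty$, either with $p$ fixed or with $p\to1$. There is $\sigma>0$
such that $g_L(s)=F(s/L)/L$ converges to $1/(\sigma s)$ in $C^2[\frac12,2]$.
\end{prop}

\begin{proof}
We show that $g_L'''$ is uniformly bounded, and then that $g_L$ converges
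pointwise.

We may assume that $\lambda\le\tau(p_*)/4$. Then (\ref{moments}) gives
$\|S_x\|_4\le Cx^C$ for $x\ge L$, and (\ref{Fnbound}) gives
$|g_L^{(j)}|\le CL^C$. Let $1\le k\le j\le L^2$, with $j$ large. By
(\ref{noreturn}) and (\ref{sandwich}), on $\cA_{2j}$ all steps counted by
$S_{kL}$ are made before $T_{2jL}\le CjL^2$. Together these bounds give
\begin{equation}\label{Stwo}
\|S_{kL}\|_2\le CkL^2\quad(k\le L),\qquad
\|S_{kL}\|_2\le Ck^CL^2\quad(\text{all }k\ge1).
\end{equation}
The variable $\Psi_k=S_{(k+1)L}-S_{kL}$ is a fixed function of $\Xi_{kL}$, and
its mean tends to $LF$. So Proposition \ref{forget} and (\ref{Stwo}) give
\begin{equation}\label{block}
|L^{-2}\EE\Psi_k-g_L(s)|\le Ce^{-k^c}\qquad(k\ge0).
\end{equation}
Let $L^2\Phi_k(s)$ be the mean number of steps counted by $\Psi_k$ that are
made before time $k^2L^2$. By the above and Cauchy--Schwarz,
$|\Phi_k-g_L|\le Ce^{-k^c}$ for $1\le k\le L$.

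Replace $s\in[0,2]$ by a complex $s'$ with $|s'|\le3$. The transition
probabilities change by $O(|s'-s|/L)$, and the changes at each vertex sum to
zero. So the likelihood ratio $\mathcal L_t$ of the first $t$ steps satisfies
\begin{equation}\label{girsanov}
E^\omega|\mathcal L_t|^2\le\exp\big(Ct|s'-s|^2/L^2\big).
\end{equation}
Thus $\Phi_k$ is analytic and bounded by $Ck^2$ within distance $1/k$ of
$[\frac12,2]$, and $|\Phi_k^{(j)}|\le Ck^{2+j}$. Choose $i$ with
$2^i\le L<2^{i+1}$, and write
\[
g_L=\Phi_1+(\Phi_2-\Phi_1)+\dots+(\Phi_{2^i}-\Phi_{2^{i-1}})
+(g_L-\Phi_{2^i}).
\]
Applying (\ref{LK}) to each bracket shows that $g_L$ and its first three
derivatives are bounded by $C$.

To find the limit we follow the method of Lebowitz and Rost \cite{LR}. Let
$\QQ$ be the law of the unbiased walk in a configuration whose law is $P$
weighted by $\deg(0)\one\{0\in I\}$. The environment seen from this walk is
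stationary, reversible and ergodic \cite{DFGW}. Fix $s$ and a large $k$. Let
$t=CkL^2$, so that $T_{2kL}\le t$ on $\cA_{2k}$. By (\ref{girsanov}), an event
about the configuration and the first $t$ steps has $\PP$-probability $o(1)$
if it has $\QQ$-probability $o(1)$.

Consider antisymmetric, translation covariant functions $\alpha$ on the open
edges of $I$, with $\|\alpha\|^2=E_\QQ\,\alpha(Z_0,Z_1)^2$. Write
$\alpha_i=\sum_{j<i}\alpha(Z_j,Z_{j+1})$. Let $d(z)$ be the mean of $\alpha$
over the open edges leaving $z$. Then $2\alpha(Z_j,Z_{j+1})$ equals
\[
[\alpha(Z_j,Z_{j+1})-d(Z_j)]-[\alpha(Z_{j+1},Z_j)-d(Z_{j+1})]
+d(Z_j)-d(Z_{j+1}).
\]
The two brackets are martingale differences, forwards and backwards in time;
this is the Lyons--Zheng decomposition. Doob's inequality gives
$E_\QQ\max_{i\le t}\alpha_i^2\le Ct\|\alpha\|^2$.

Let $\xi(z,z')=z_1'-z_1$. Let $\Theta$ be its orthogonal projection onto the
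divergence-free functions, extended by $0$ to closed edges. For fixed $p$, the
difference $\xi-\Theta$ is a limit of gradients of bounded covariant
functions, whose sums telescope. If $p\to1$, then
$\|\xi-\Theta\|\le\|\xi-\phi\|\to0$, where $\phi$ is the flow of Claim
\ref{mass}. In both cases $\max_{i\le t}|X_i-\Theta_i|=o(L)$ in probability.

For the biased walk at $z$, the next increment of $\Theta_i$ has mean
\[
\frac{(\beta-1)\,\Theta(z,z+e_1)}{\deg(z)+\beta-1}.
\]
Let $\sigma=E_\QQ[\Theta(0,e_1)/\deg(0)]$ for fixed $p$, and $\sigma=\frac14$
if $p\to1$. With probability tending to $1$, the partial sums of these means
are $\sigma si/L+o(L)$ uniformly in $i\le t$, and the conditional second
moments sum to at most $Ct$. Under $\QQ$ this follows from the ergodic theorem
for fixed $p$, and from $\|\xi-\Theta\|\to0$ if $p\to1$. It then transfers to
$\PP$. Doob's inequality for the stopped martingale part now shows that
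\[
\max_{i\le t}|X_i-\sigma si/L|\le k^{3/4}L
\]
with $\PP$-probability at least $1-Ck^{-1/2}-o(1)$.

On $\cA_{2k}$, (\ref{noreturn}) and (\ref{sandwich}) give
$T_{kL}-T_{3\sqrt kL}\le S_{kL}\le T_{(k+3\sqrt k)L}$. On the intersection of
these events, therefore, $\sigma sS_{kL}/L^2=k+O(k^{3/4})$. By (\ref{Stwo}),
the same estimate holds in expectation once $L$ is large. On the other hand,
(\ref{block}) gives $\EE S_{kL}/L^2=kg_L(s)+O(1)$. Letting $L\to\infty$ and
then $k\to\infty$ yields $\sigma sg_L(s)\to1$. In particular $\sigma>0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof1}

Fix $p\in(\frac12,1)$. One more estimate is needed to prevent the zeros of
$F'$ from accumulating inside $(0,2\tau)$.

\begin{lemma}\label{quasi}
For every compact interval $J\subset(0,2\tau)$ there is $C$ such that
$|F^{(j)}|\le\big(Cj\log(j+2)\big)^j$ on $J$ for all $j\ge1$.
\end{lemma}

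\begin{proof}
Here the constants depend on $p$ and $J$, but not on $j$. We work on a
slightly larger compact interval $J'\subset(0,2\tau)$. For $x\ge2$, let
$D_x=(-x,3x)\times(-x^C,x^C)$, with $C$ as in Lemma \ref{expback}. Let
$\alpha\in(0,\frac12)$ be small. Let $H_x(\lambda)$ be the mean number of
steps counted by $\sum_{n\le\alpha x}N_{x,n}$ that are made before leaving
$D_x$.

By Lemma \ref{expback}, there are no later counted steps, except with
probability $Ce^{-cx}$. Combine this with (\ref{moments}) and the exponential
bound of Proposition \ref{forget}, as in the proof of (\ref{cauchy}). Using
also (\ref{Fnbound}), we get on $J'$
\[
|F-H_x|\le Cx^C\beta^{\alpha x}e^{-cx}+\sum_{n>\alpha x}F_n\le Ce^{-c'x},
\]
once $\alpha$ is fixed small enough.

The function $H_x$ has the form (\ref{FnM}), with $D_x$ as the rectangle. This
rectangle has $x^C$ edges but only $O(x)$ levels. By Lemma \ref{complex}(c),
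$H_x$ is analytic and bounded by $e^{Cx}$ in the disc of radius $c/\log x$
around each point of $J$. On the real diameter of this disc,
$|H_{x+1}-H_x|\le Ce^{-c'x}$. Apply the two-constants theorem in each
half-disc. It gives $|H_{x+1}-H_x|\le Ce^{-c'x/2}$ in a concentric disc whose
radius is smaller by a constant factor. By Cauchy's estimate,
\[
|F^{(j)}|\le C^jj!\sum_{x\ge2}(\log x)^je^{-c'x/2}.
\]
For $j\ge2$ we have $\log x\le\log j+x/j$, so
$(\log x)^j\le(\log j)^je^{x/\log j}$. The sum is thus at most $C(\log j)^j$
for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{series}, $v$ is positive and smooth on $(1,\beta_c)$. By
Lemma \ref{lower}, $F=\infty$ for $\beta\ge\beta_c$, and $F\to\infty$ as
$\beta\uparrow\beta_c$. This proves the first assertion.

Proposition \ref{small} gives $F'<0$ near $\lambda=0$. For $\lambda$ near
$2\tau$, apply Proposition \ref{deep} to all but finitely many terms of the
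series. The remaining terms are smooth across $2\tau$. We obtain
$F'\ge\frac12F-C$, so $F'>0$ near $2\tau$.

The zeros of $F'$ thus lie in a compact subinterval of $(0,2\tau)$. If there
were infinitely many, $F'$ would vanish to infinite order at an accumulation
point. But $\sum1/(j\log(j+2))=\infty$. By the Denjoy--Carleman theorem
\cite[Theorem 1.3.8]{Ho}, a function which satisfies the bounds of Lemma
\ref{quasi} and vanishes to infinite order at a point is identically zero. So
$F$ would be constant, which is false. Hence $F'$ has finitely many zeros.
Those at which it changes sign are $\log\beta_1,\dots,\log\beta_{2k-1}$.
\end{proof}

\section{Proof of Theorem \ref{largep}}\label{sec:proof2}

By Proposition \ref{small} with $p\to1$, there is $\lambda_0>0$ such that
$F''>0$ on $(0,\lambda_0]$ for all $p$ close to $1$. So let
$\lambda_0\le\lambda<2\tau$. Then $L$ is bounded and $1/\beta\ge\eps^2$.

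Choose a power $n_1$ of $\tau$ such that Proposition \ref{deep} applies for
$n>n_1$, with errors summing to $O(\eps^{10})$. Then choose a larger power $M$
of $\tau$ such that $\beta^n\delta(M)=O(\eps^{10})$ for $n\le n_1$. By
(\ref{approx}), for these $n$ we may replace $F_n$ and its derivatives by
those of $F_{n,M}$. We write $\tO$ for bounds which hold up to a power of
$\tau\sim\log(1/\eps)$.

For $p=1$, only depth $0$ occurs, and
$F=F_0=\overline F:=(\beta+3)/(\beta-1)$. For $p<1$, except with probability
$\tO(\eps)$, all edges touching $\Lambda_{2M}$ are open and all its vertices
have $b(z)=z_1+1$. The sum in (\ref{FnM}) is then the same as for $p=1$. On
the exceptional event, and for the value at $p=1$, we use Lemma
\ref{complex}(b). This gives
\begin{equation}\label{zero}
F_0^{(j)}=\overline F^{(j)}+\tO(\eps/\beta)\qquad(j=1,2).
\end{equation}
For $1\le n\le n_1$, Lemmas \ref{complex}(b) and \ref{deadend} show that the
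first two derivatives of $\beta^{-n}F_{n,M}$ are $\tO(a_n/\beta)$. Since
$a_n\beta^{n-1}\le\eps e^{-2\tau}\le9\eps^3$, we get
\begin{equation}\label{shallow}
F_n^{(j)}=n^jF_n+\tO(\eps^3)\qquad(j=1,2).
\end{equation}
Now $\overline F''=4\beta(\beta+1)/(\beta-1)^3\ge4/\beta$, and every $F_n$ is
nonnegative. Summing (\ref{zero}), (\ref{shallow}) and the bounds of
Proposition \ref{deep} gives
\[
F''\ge\frac4\beta-\tO\Big(\frac\eps\beta+\eps^3\Big)>0
\]
for small $\eps$. So $F$ is strictly convex on $(0,2\tau)$, and $k=1$.

It remains to locate the maximizer. Let $\beta=\kappa\eps^{-3/2}$ with
$\kappa>0$ fixed. By (\ref{approx}) and (\ref{Fnbound}),
$\sum_{n\ge2}|F_n'|=\tO(\eps^2)$. We claim that $F_1\sim\eps^3\beta$.

A step of depth one requires a closed dual arc with at least three edges.
Outside an event of probability $\tO(\eps^4)$, the sum defining $F_{1,M}$ is
therefore nonempty exactly in the following configurations. For some $y$, the
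only closed edges touching $\Lambda_{2M}$ are those above, below and to the
right of its vertex $(M+2,y)$. Each of these has probability
$\eps^3(1+o(1))$.

In each of them, Lemma \ref{complex}(b) shows that $\beta^{-1}$ times the sum
is within $\tO(1/\beta)$ of its limit as $\beta\to\infty$. In this limit the
walk runs along the axis until it meets a closed edge, so only $y=0$
contributes. For $y=0$ the walk reaches $(M+1,0)$, whose resistance to the
boundary is asymptotic to $\frac12\beta^{-M-1}$. The dead end edge has weight
$\beta^{M+2}$ and is counted in both directions. So the limit is $1$, which
proves the claim.

With (\ref{zero}) and (\ref{shallow}), we conclude that
\[
F'=\eps^{3/2}\Big(\kappa-\frac4\kappa+o(1)\Big).
\]
For small $\eps$ this is negative if $\kappa<2$ and positive if $\kappa>2$.
Hence $\beta_1\sim2\eps^{-3/2}$. \qed

\end{document}
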